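# Local zeta functions of prehomogeneous vector spaces and roots of graded Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(G,V)$ be a reductive prehomogeneous vector space. By a construction of Rubenthaler, the roots of $G$ and the weights of $V$ are the roots of degree $0$ and $1$ of a graded Lie algebra. We express Igusa's $p$-adic zeta function of the relative invariants by an explicit formula in these roots. The formula holds for every such space, regular or not, outside an explicit finite set of primes. In particular the zeta function is given by one rational function of $q$ and $q^{-s}$, independent of the field. For a class containing all regular spaces and all spaces of parabolic type, we also construct a normal crossing model of the singular set. From it we deduce a formula for the roots of the $b$-function, that is, for the zeta function over $\mathbb C$.

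**Contents.** 1. Introduction. 2. Roots and Euler integrals. 3. The $p$-adic zeta function. 4. A normal crossing model. 5. The $b$-function.

## 1. Introduction

A *reductive prehomogeneous vector space* is a representation $V$ of a connected complex reductive group $G$ which has a dense orbit. A *relative invariant* is a nonconstant polynomial $f$ with $f(gx)=\chi(g)f(x)$ for some character $\chi$. The arithmetic and the analysis of $V$ are governed by the local zeta functions of $f$. Over a non-archimedean local field $K$, with ring of integers $\mathcal O$ and residue field $\mathbb F_q$, this is Igusa's integral
$$Z_K(s)=\int_{V(\mathcal O)}|f(x)|^s\,dx .$$
Over $\mathbb C$ it is, up to an elementary factor, $\prod_j\Gamma(s+\beta_j)$, where the $-\beta_j$ are the roots of Sato's $b$-function [Ig2].

If $V$ is the piece of degree $1$ of a graded semisimple Lie algebra, it is said to be *of parabolic type*, and much of its structure can be read from a root system. Rubenthaler [Ru] proved that every representation of $G$ is the piece of degree $1$ of a graded Lie algebra, usually of infinite dimension. He also carried over to this setting the link between relative invariants and $\mathfrak{sl}_2$-triples. The roots $\alpha$ of $G$ and the weights $w$ of $V$ thus become the roots of degree $0$ and $1$ of one algebra. Can the local zeta functions be written down from these roots?

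Our main result is that they can. For every reductive prehomogeneous vector space, and every residue characteristic outside an explicit finite set,
$$Z_K(s)=\lim_{R\to\infty}\ \sum_F(-1)^{\dim F}\,\frac{W(q^{-1})}{W_F(q^{-1})}\;q^{\,\sum_{\alpha(F)>0}\lceil\alpha(F)\rceil-\sum_{w(F)>0}\lceil w(F)\rceil-s\lfloor\chi(F)\rfloor}.$$
Here we take the part $\chi\ge0$ of the dominant chamber, truncated at radius $R$, and $F$ runs over the open faces cut out in it by the integral level sets of the $\alpha$, the $w$ and $\chi$. The symbols $W(\cdot)$ and $W_F(\cdot)$ denote the Poincaré polynomials of the Weyl group and of the stabilizer of $F$. The limit can be evaluated as a finite sum of geometric series.

Until now these functions were computed one space at a time. Igusa and others found $Z_K$ for most of the 29 irreducible regular types of [SK]; see [Ig2]. To our knowledge no formula was known for $(SL_5\times GL_4,\Lambda^2\mathbb C^5\otimes\mathbb C^4)$. Nor was it known in general that $Z_K$ is *universal* in the sense of [Ig1], that is, given by one rational function of $q$ and $q^{-s}$.

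The $b$-functions of the irreducible spaces were obtained by microlocal calculus [SKKO, Ki]. A uniform expression is known for the commutative parabolic type [MRS]. Other spaces of parabolic type were treated case by case in [Uk, Wa], and many quiver spaces by reduction methods in [Lo1, Lo2]. The roots modulo $\mathbb Z$ are studied in [DG].

The paper is arranged as follows.

Section 2 fixes the notation. In section 3.1 we attach to a vector $x$ a convex subset of the Bruhat–Tits building, as in [GKM, RY]. In section 3.2 we prove that the valuation of $f(x)$ is the maximum of $\chi$ on this set (Proposition 3.2.2). This is a form, rational over $K$, of the non-archimedean Kempf–Ness theorem [Bu]. In section 3.3 we detect whether a convex set is empty by its Euler characteristic, a device familiar from Kottwitz's Euler–Poincaré functions [Ko]. Integration over $x$ then gives the formula, for several invariants at once (Theorem 3.3.1). In section 3.4 we sum it over cones, as Denef and Hoornaert do for nondegenerate polynomials [DH], and obtain the universal zeta function (Theorem 3.4.1).

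Sections 4 and 5 require an assumption (C), which holds for all regular spaces and all spaces of parabolic type. In section 4 we construct, from a toroidal compactification of a reductive group, a proper map on which $f$ has normal crossings (Proposition 4.2.1). Its boundary is described by Hessenberg varieties (Proposition 4.3.1).

In section 5.1 we express the $\beta_j$ by the nearby cycles of $f$, in a way close to the work of Lőrincz and Yang [LY]. In section 5.2 we compute on the model, using Bott's formula as Raicu does in [Ra]. The result is Theorem 5.3.1. It takes a simpler form for the parabolic type (Corollary 5.4.1).

## 2. Roots and Euler integrals

### 2.1. Roots of degree $0$ and $1$

Let $(G,V)$ be a reductive prehomogeneous vector space. We may assume that the kernel of the representation is finite. Let $T$ be a maximal torus, with lattices of characters and cocharacters $X^*$ and $X_*$. Put $\mathfrak a=X_*\otimes\mathbb R$, and let $\mathfrak a^+$ be the closed dominant chamber.

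By [Ru, Theorem 3.1.2], $V^*\oplus\mathfrak g\oplus V$ is the local part of a graded Lie algebra. We only need its roots of degree $0$ and $1$. These are the set $\Delta_0$ of roots of $G$ and the family $\Delta_1$ of weights of $V$, counted with multiplicity.

For a $T$-module $E$ and $\xi\in\mathfrak a$, we write $E^{\xi>0}$ for the sum of the weight spaces $E_\mu$ with $\mu(\xi)>0$, and similarly for other signs. Recall from [SK] that a rational function which is semi-invariant under $G$ is homogeneous, and is determined up to a scalar by its character. It is a Laurent monomial in finitely many irreducible polynomials, the *fundamental* relative invariants.

### 2.2. Integration with respect to the Euler characteristic

Consider the functions on $\mathfrak a$ which are finite linear combinations of indicator functions $1_F$ of bounded, relatively open convex polyhedra. The Euler characteristic with compact supports is additive. Hence there is a unique linear form on these functions such that
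$$\int 1_F\,d\mathrm{eu}=(-1)^{\dim F}.$$

## 3. The $p$-adic zeta function

We take for $G$ the split group scheme over $\mathbb Z$ and for $V$ a $G$-stable lattice. Let $f_1,\dots,f_l$ be relative invariants with characters $\chi_1,\dots,\chi_l$, scaled to be primitive polynomials over $\mathbb Z$.

Let $K$ be a non-archimedean local field of any characteristic, with valuation $\operatorname{ord}$, uniformizer $\varpi$ and residue field $k=\mathbb F_q$ of characteristic $p$. Give $V(\mathcal O)$ volume $1$. With $t_i=q^{-s_i}$, we study
$$Z_K=\int_{V(\mathcal O)}\prod_i t_i^{\operatorname{ord}f_i(x)}\,dx .$$

### 3.1. Lattices and the building

Let $\mathcal B$ be the extended building of $G(K)$; see [Ti]. We identify the apartment of $T$ with $\mathfrak a$ in such a way that $G(\mathcal O)$ fixes $0$ and $\lambda(\varpi)$ acts as the translation by $\lambda\in X_*$. Any two points lie in an apartment $g\mathfrak a$, and nonempty convex subsets are contractible.

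A character $\chi$ of $G$ defines a function on $\mathcal B$ by $\chi(g\xi)=\operatorname{ord}\chi(g)+\chi(\xi)$. It is affine on apartments. If $E$ is a $G$-module which is free of finite rank over $\mathbb Z$, put
$$E_\xi=\bigoplus_\mu\varpi^{\lceil\mu(\xi)\rceil}E_\mu(\mathcal O),\qquad E_{g\xi}=gE_\xi\qquad(\xi\in\mathfrak a,\ g\in G(K)).$$

**Lemma 3.1.1.**

1) *The lattice $E_b$ is well defined for $b\in\mathcal B$. For $x\in E(K)$, the set $\{b: x\in E_b\}$ is convex.*

2) *If $x\in V_b$, then $\operatorname{ord}f_i(x)\ge\chi_i(b)$.*

3) *Each $G(\mathcal O)$-orbit in $\mathcal B$ contains exactly one point $\xi\in\mathfrak a^+$. Its cardinality is*
$$\frac{W(q^{-1})}{W_\xi(q^{-1})}\;q^{\sum_{\alpha(\xi)>0}\lceil\alpha(\xi)\rceil}.$$

*Proof.* 1) The family $(E_\xi)$ is equivariant under the normalizer of $T$ in $G(K)$. The stabilizer of $\xi$ is generated by elements of this normalizer and by the root elements $u_\alpha(c)$ with $\operatorname{ord}c\ge\alpha(\xi)$. The latter map $E_\mu(\mathcal O)$ into $\sum_{n\ge0}c^nE_{\mu+n\alpha}(\mathcal O)$, so they preserve $E_\xi$. Thus $E_b$ is well defined. On each apartment the condition $x\in E_b$ is a system of linear inequalities, which gives convexity.

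2) We may take $b\in\mathfrak a$. Then it suffices to note that every monomial of $f_i$ has weight $\chi_i$ and an integral coefficient.

3) The first assertion is the Cartan decomposition. The stabilizer of $\xi$ in $G(\mathcal O)$ is generated by $T(\mathcal O)$ and the $u_\alpha(c)$ with $\operatorname{ord}c\ge\max(0,\alpha(\xi))$. Its image in $G(k)$ is the parabolic subgroup with roots $\alpha(\xi)\le0$, which has index $q^{\#\{\alpha:\alpha(\xi)>0\}}W(q^{-1})/W_\xi(q^{-1})$. By the Iwahori factorization, its intersection with the first congruence subgroup has index $\prod_{\alpha(\xi)>0}q^{\lceil\alpha(\xi)\rceil-1}$ in that subgroup. ∎

### 3.2. The valuation of a relative invariant

**Definition 3.2.1.** Let $N$ be the least positive integer which kills the torsion of $X^*/\mathbb Z\Psi$ for every subset $\Psi\subset\Delta_1$. A prime is *good* if it does not divide $N$.

For a space of parabolic type in an adjoint simple group, every prime which is good for that group in the usual sense is good. In particular every $p>5$ is good.

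We use two results of invariant theory. A vector is *unstable* if $0$ lies in the closure of its orbit.

* [Se, Theorem 1]. Let $G$ act linearly on a lattice $E$. A geometric point of $E$ at which all homogeneous elements of positive degree of $\mathbb Z[E]^G$ vanish is unstable.
* [Ke, §§3, 4]. An unstable vector has a canonical nonempty set of *optimal* cocharacters, each of which drives it to $0$. They define one parabolic subgroup, and every maximal torus of this subgroup contains one of them. If the vector is rational over a perfect field, so is some optimal cocharacter.

**Proposition 3.2.2.** *Suppose that $p$ is good. Let $x\in V(\mathcal O)$ with all $f_i(x)\neq0$. There exists $b\in\mathcal B$ such that $x\in V_b$ and $\chi_i(b)=\operatorname{ord}f_i(x)$ for all $i$.*

*Proof.* Put $f=\prod f_i$, and let $\chi$ be its character. By Lemma 3.1.1 it is enough to find $b$ with $x\in V_b$ and $\chi(b)=\operatorname{ord}f(x)$.

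The set $C=\{b:x\in V_b\}$ contains $0$, and $\chi$ is bounded above on it. A nonempty intersection $C\cap g\mathfrak a$ is defined by inequalities $w(\xi)\le n_w$ with $n_w\in\mathbb Z$. On it, $\chi$ attains its maximum along a minimal face. Such a face is an affine space defined by some of the equations $w(\xi)=n_w$, so it meets $N^{-1}X_*$. All these maxima therefore lie in $N^{-1}\mathbb Z$. Hence $\chi$ attains its maximum on $C$ at a point $g\xi$ with $N\xi\in X_*$. Put $y=g^{-1}x\in V_\xi$, and suppose that $\operatorname{ord}f(y)>\chi(\xi)$.

Let $\varpi'$ be an $N$-th root of $\varpi$, and put $\tau=(N\xi)(\varpi')$. The vector $\tau^{-1}y$ is integral over $K(\varpi')$. Let $\bar y\in V(k)$ be its reduction. Then $f(\bar y)=0$, and $\bar y_w\ne0$ exactly when $\operatorname{ord}y_w=w(\xi)$.

Since $p\nmid N$, there is a primitive $N$-th root of unity $\varepsilon\in\bar k$. The element $\theta=(N\xi)(\varepsilon)$ fixes $\bar y$. Its connected centralizer $G_\theta$ is the split $k$-group with maximal torus $T$ and roots $\{\alpha:\alpha(\xi)\in\mathbb Z\}$.

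Let $G$ act on $V\oplus\mathbb Z$ by $g(y,z)=(gy,\chi(g)^{-1}z)$. As $V$ is prehomogeneous and $f$ is primitive, the ring of invariants is $\mathbb Z[fz]$. Thus $(\bar y,1)$ is unstable. The element $\theta$ only rescales its last coordinate, which does not change the optimal cocharacters. So $\theta$ normalizes the optimal parabolic subgroup. Being semisimple, it lies in a maximal torus of that subgroup, and therefore commutes with an optimal cocharacter. Hence $(\bar y,1)$ is unstable for $G_\theta$.

Now apply the rationality statement to $G_\theta$, and use the conjugacy of maximal split tori. We obtain $\bar g\in G_\theta(k)$ and $\lambda\in X_*$ such that
$$\bar g\bar y\in V^{\lambda<0},\qquad\chi(\lambda)>0 .$$
The group $G_\theta(k)$ is generated by $T(k)$ and its root subgroups. For $\alpha(\xi)\in\mathbb Z$ and $c\in\mathcal O$, the element $\tau u_\alpha(c)\tau^{-1}=u_\alpha(\varpi^{\alpha(\xi)}c)$ lies in $G(K)$ and fixes $\xi$. After changing $g$ by an element fixing $\xi$, we may therefore assume that $\bar g=1$.

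We then have $w(\lambda)<0$ whenever $\operatorname{ord}y_w=w(\xi)$. So $y\in V_{\xi+\delta\lambda}$ for small $\delta>0$. Since $\chi(\lambda)>0$, this contradicts maximality. ∎

### 3.3. The formula

For $\xi\in\mathfrak a^+$ put
$$e(\xi)=\sum_{w\in\Delta_1,\ w(\xi)>0}\lceil w(\xi)\rceil-\sum_{\alpha\in\Delta_0,\ \alpha(\xi)>0}\lceil\alpha(\xi)\rceil,\qquad
\varphi(\xi)=\frac{W(q^{-1})}{W_\xi(q^{-1})}\,q^{-e(\xi)}\prod_it_i^{\lfloor\chi_i(\xi)\rfloor}.$$
Let $\|\xi\|=\sum_{w\in\Delta_1}|w(\xi)|$. This is a norm, because the representation has finite kernel. Set
$$\mathfrak c=\{\xi\in\mathfrak a^+:\chi_i(\xi)\ge0\text{ for all }i\},\qquad\mathfrak c_R=\{\xi\in\mathfrak c:\|\xi\|\le R\}\quad(R\in\mathbb N).$$

**Theorem 3.3.1.** *Let $(G,V)$ be any reductive prehomogeneous vector space. If $p$ is good, then*
$$Z_K=\lim_{R\to\infty}\int_{\mathfrak c_R}\varphi\,d\mathrm{eu},$$
*the limit being taken coefficient by coefficient in $t_1,\dots,t_l$.*

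*Proof.* Let $E$ be the exterior algebra of $V\oplus V^*$. The largest value at $\xi$ of a weight of $E$ is $\|\xi\|$. Therefore
$$\mathcal B_R:=G(\mathcal O)\cdot\{\xi\in\mathfrak a^+:\|\xi\|\le R\}=\{b:\varpi^RE(\mathcal O)\subset E_b\}.$$
This set is convex by Lemma 3.1.1. So for $a\in\mathbb N^l$ and $x\in V(\mathcal O)$ the set
$$C_{a,R}(x)=\{b\in\mathcal B_R:\ x\in V_b,\ \chi_i(b)\ge a_i\text{ for all }i\}$$
is convex.

Subdivide the polytope $\mathfrak c_R$ by the integral level sets of the roots, the weights and the $\chi_i$. On an open face $F$, the lattice $V_\xi$ and the stabilizer of $\xi$ in $G(\mathcal O)$ are constant. The $G(\mathcal O)$-translates of the faces form a finite polyhedral complex, and $C_{a,R}(x)$ is a subcomplex. It is empty or contractible. Hence
$$1_{\{C_{a,R}(x)\ne\emptyset\}}=\sum_{F:\ \chi_i(F)\ge a_i\ \forall i}(-1)^{\dim F}\sum_{F'\in G(\mathcal O)F}1_{V_{F'}}(x).$$

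We integrate over $x\in V(\mathcal O)$. The volume of $V(\mathcal O)\cap V_{F'}$ is $q^{-\sum_{w(F)>0}\lceil w(F)\rceil}$, and the number of faces $F'$ is given by Lemma 3.1.1. Thus
$$\operatorname{vol}\{x:C_{a,R}(x)\neq\emptyset\}=\int_{\mathfrak c_R\cap\{\chi_i\ge a_i\ \forall i\}}\frac{W(q^{-1})}{W_\xi(q^{-1})}\,q^{-e(\xi)}\,d\mathrm{eu}.\tag{3-3-1}$$
The sets on the left increase with $R$. By Lemma 3.1.1 and Proposition 3.2.2, their union is $\{x:\operatorname{ord}f_i(x)\ge a_i\ \forall i\}$, up to a set of measure zero. Let $R$ tend to infinity and take successive differences in $a_1,\dots,a_l$. This gives the equality of the coefficients of $t^a$. ∎

**Remark 3.3.2.** For $l=1$ one may replace $\chi\ge a$ by $\chi=a$ in (3-3-1). Indeed the convex set $C_{0,R}(x)$ contains $0$, so it meets $\{\chi\ge a\}$ if and only if it meets $\{\chi=a\}$.

### 3.4. Universal zeta functions

Cut $\mathfrak c$ by the hyperplanes $w=0$, and refine the result to a simplicial fan without adding rays. For a cone $\tau$ of this fan, let $\tau(1)\subset X_*$ be the set of its primitive generators, and let
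$$\Pi_\tau=\Big\{\sum_{\sigma\in\tau(1)}c_\sigma\sigma:\ 0<c_\sigma\le1\Big\}.$$
The zero cone is included. Write $t^{\chi(\sigma)}=\prod_it_i^{\chi_i(\sigma)}$. Regard $q$ as an indeterminate, and define
$$\mathcal Z(q,t,u)=\sum_\tau\frac{\int_{\Pi_\tau}\varphi(\xi)\,u^{\lceil\|\xi\|\rceil}\,d\mathrm{eu}}{\prod_{\sigma\in\tau(1)}\big(1-q^{-e(\sigma)}t^{\chi(\sigma)}u^{\|\sigma\|}\big)}.$$
The sum is finite, and the numerators belong to $\mathbb Z[q^{\pm1},t,u]$.

**Theorem 3.4.1.**

1) *The rational function $\mathcal Z$ has no pole along $u=1$. For every $K$ of good residue characteristic, $Z_K=\mathcal Z(q,t,1)$.*

2) *A denominator of $\mathcal Z(q,t,1)$ over $\mathbb Q(q)$ is $\prod_\sigma(1-q^{-e(\sigma)}t^{\chi(\sigma)})$, where $\sigma$ runs over the generators with $t^{\chi(\sigma)}\neq1$.*

*Proof.* The relative interior of $\tau$ is the disjoint union of the translates of $\Pi_\tau$ by the monoid generated by $\tau(1)$. On it, translation by $\sigma\in\tau(1)$ multiplies $\varphi(\xi)u^{\lceil\|\xi\|\rceil}$ by $q^{-e(\sigma)}t^{\chi(\sigma)}u^{\|\sigma\|}$. Hence
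$$\mathcal Z=\sum_{R\ge0}u^R\int_{\mathfrak c_R\setminus\mathfrak c_{R-1}}\varphi\,d\mathrm{eu},$$
where $\mathfrak c_{-1}=\emptyset$. Let $q$ be a power of a good prime. By Theorem 3.3.1 and Abel's theorem, the coefficient of $t^a$ in $\mathcal Z$ tends to that in $Z_K$ as $u\to1^-$.

Multiply $\mathcal Z$ by the product of the denominator factors which involve $t$. We get a polynomial in $t$. Its coefficients have the form $P(q,u)/\big((1-u)^nD(q,u)\big)$, where $P$ and $D$ are Laurent polynomials and $D(q,1)\ne0$ for $q>1$. They have finite limits at $u=1$ for infinitely many values of $q$. So $(1-u)^n$ divides $P$, and both assertions follow. ∎

**Example 3.4.2.** For binary cubic forms, the weights are $c,\ c+d,\ c+2d,\ c+3d$ and the positive root is $d$. The discriminant has $\chi=4c+6d$, and $N=6$.

Use Remark 3.3.2, with $d$ as parameter on the half-line $\chi=a$. The integral is the value of the integrand at $d=0$ plus the sum of its jumps from the left. These occur only where $c$ or $c+d$ is a nonnegative integer. So the volume of $\{\operatorname{ord}f\ge a\}$ is
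$$q^{-4\lceil a/4\rceil}+(1-q^{-2})\sum_{\substack{4n+m=a\\ n\ge0,\ m\ge1}}\Big(q^{-4n-\lceil m/3\rceil-\lceil m/2\rceil}+q^{-3n-m-\max(0,\lfloor n-m/2\rfloor+1)}\Big).$$
Summation gives back Igusa's formula
$$Z_K=\frac{(1-q^{-1})(1-q^{-2})(1-q^{-5}t^5)}{(1-q^{-1}t)(1-q^{-2}t^2)(1-q^{-5}t^6)}.$$

**Example 3.4.3.** The space $\Lambda^2\mathbb C^5\otimes\mathbb C^4$ is of parabolic type in $E_8$. Theorem 3.4.1 therefore gives the zeta function of its invariant of degree $40$ for every $p>5$.

## 4. A normal crossing model

From now on the base field is $\mathbb C$, and $f$ is a relative invariant with character $\chi$.

Let $U$ be the affine open set where no fundamental relative invariant vanishes. Its invariant functions are constant, so it contains a unique closed orbit $Gx_0$. The stabilizer $H$ of $x_0$ is reductive, by Matsushima's theorem. We normalize $f$ by $f(x_0)=1$, and we make the following assumption.

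**Assumption (C).** *Some cocharacter $\eta$ of $H$ has only negative weights on $V/\mathfrak gx_0$.*

### 4.1. Reduction to a finite stabilizer

**Lemma 4.1.1.** *Assumption (C) holds if $V$ is regular or of parabolic type.*

*Proof.* In the regular case $U$ is the open orbit [SK], so $V=\mathfrak gx_0$.

In the parabolic case, complete $x_0$ to a graded $\mathfrak{sl}_2$-triple $(y,h,x_0)$. Let $H_0$ be the element which acts by $2i$ in degree $i$. Then $h-H_0$ kills $x_0$ and is the differential of a cocharacter. We have $V=\mathfrak gx_0\oplus(V\cap\ker\operatorname{ad}y)$, and the eigenvalues of $h-H_0$ on the second summand are at most $-2$. ∎

The assumption fails for some non-regular spaces, and we make no claim about their $b$-functions.

Let $S$ be a maximal torus of $H$ containing $\eta$, and choose $T\supset S$. Let $\Delta_i'$ consist of the elements of $\Delta_i$ which are trivial on $S$, and $\Delta_i''$ of the others. After perturbing $\eta$ in $S$, we may assume that no element of $\Delta_0''\cup\Delta_1''$ vanishes on it. Put
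$$G_1=Z_G(S)/S,\qquad T_1=T/S,\qquad V_1=V^S.$$
The roots of $G_1$ form $\Delta'_0$, and the weights of $V_1$ form $\Delta'_1$. Let $Q$ be the parabolic subgroup with Lie algebra $\mathfrak g^{\eta\le0}$, and $N_Q$ its unipotent radical. Then $B=H\cap SN_Q$ is a Borel subgroup of $H^0$. We denote the Weyl group of $H^0$ by $W_H$.

**Lemma 4.1.2.**

1) *The map $g\mapsto gx_0$ is a finite étale covering $G_1\to U\cap V_1$.*

2) *Put $Y=G\times_{SN_Q}(x_0+V^{\eta<0})$. The natural map $Y\to U$ is smooth and proper, and its fibre over $x_0$ is $H/B$.*

*Proof.* 1) By (C) we have $V_1=(\mathfrak gx_0)^S$, so $G_1x_0$ is dense in $V_1$. As $Gx_0$ is closed in $U$, it contains $U\cap V_1$. Thus $S$ is a maximal torus of the reductive stabilizer of every point of $U\cap V_1$. The stabilizers in $G_1$ are therefore finite. All $G_1$-orbits in $U\cap V_1$ are then open, so there is only one.

2) Relative invariants are $S$-invariant, so on $V^{\eta\le0}$ they factor through the projection to $V_1$. By 1), $Y$ is finite over $G\times_Q(U\cap V^{\eta\le0})$, which is proper over $U$.

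By (C), the map is smooth at $[1,x_0]$. As $\tau\to\infty$, $\eta(\tau)$ contracts $x_0+V^{\eta<0}$ to $x_0$. By equivariance the map is smooth everywhere.

The intersection $Gx_0\cap(x_0+V^{\eta<0})$ contains $N_Qx_0$ and has the same tangent space at $x_0$. The two sets thus agree near $x_0$, and the contraction shows that they are equal. Hence the fibre is $HN_Q/SN_Q=H/B$. ∎

### 4.2. The compactification

Choose a smooth fan $\Sigma$ which subdivides the dominant chamber of $T_1$ and refines the hyperplanes $w=0$ for $w\in\Delta_1'$. For a primitive generator $\sigma$ of a ray of $\Sigma$, let $P_1=L_1N_1$ and $P_1^-=L_1N_1^-$ be the parabolic subgroups of $G_1$ whose roots satisfy $\alpha(\sigma)\ge0$ and $\alpha(\sigma)\le0$ respectively. Write $V_1=V^-\oplus V^0\oplus V^+$ according to the sign of $w(\sigma)$.

Let $\overline G_1$ be the toroidal embedding of $G_1$ defined by $\Sigma$. We use the following facts ([BK, §6.2], [Br, Appendix]).

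* It is a smooth complete $G_1\times G_1$-variety. Its boundary is a simple normal crossing divisor with components $D_\sigma$.
* It is covered by the translates of an open subset which is the product of two opposite maximal unipotent subgroups and the toric variety of $\Sigma$.
* The points lying on $D_\sigma$ and on no other component form one orbit. The curve $\sigma(\tau)$ meets it transversally at $\tau=0$, in a point $z_\sigma$.
* The stabilizer of $z_\sigma$ is generated by $N_1^-\times N_1$, the diagonal of $L_1$, and $\sigma(\mathbb C^*)\times1$.

For $g\in G_1$, let $\Gamma_g=\{(x,gx)\}\subset V_1\oplus V_1$ be its graph. On each affine toric chart, either $z^w$ or $z^{-w}$ is regular, for every $w\in\Delta'_1$. Hence the equivariant map $g\mapsto\Gamma_g$ extends to a morphism from $\overline G_1$ to the Grassmannian. Its value at $z_\sigma$ is
$$\Gamma_{z_\sigma}=\{(x,v):\ x\in V^0\oplus V^+,\ v\in V^-\oplus V^0,\ x^0=v^0\}.\tag{4-2-1}$$
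Define
$$\overline Y_1=\{(\gamma,v)\in\overline G_1\times V_1:(x_0,v)\in\Gamma_\gamma\},\qquad
\overline Y=G\times_Q\big(\overline Y_1\times_{V_1}V^{\eta\le0}\big).$$
Let $\pi:\overline Y\to V$ be the natural map. The part of $\overline Y$ where $\gamma\in G_1$ is $Y$.

**Proposition 4.2.1.** *The variety $\overline Y$ is smooth and $\pi$ is proper. The inverse images $E_\sigma$ of the $D_\sigma$ are smooth divisors, possibly empty, with normal crossings. Their union is $\overline Y\setminus Y$, and $\operatorname{div}(f\circ\pi)=\sum_\sigma\chi(\sigma)E_\sigma$.*

*Proof.* The total space of the vector bundle $\Gamma$ on $\overline G_1$ is smooth, with a normal crossing boundary. The map $(\gamma,x,v)\mapsto x$ is equivariant for the second factor $G_1$, and this factor preserves each boundary stratum. Since $x_0$ has an open orbit, it is a regular value on every stratum. So the fibre $\overline Y_1$ is smooth and transversal to the boundary. It is closed in $\overline G_1\times V_1$, hence proper over $V_1$.

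These properties pass to $\overline Y$. Finally $f(gx_0)=\chi(g)$, and $\chi$ has order $\chi(\sigma)$ along $D_\sigma$. ∎

### 4.3. The boundary

Fix $\sigma$ with $\chi(\sigma)>0$, and lift it to a cocharacter of $T$. Put $\zeta=\sigma+n\eta$ with $n$ large. Let $P$ be the parabolic subgroup of $G$ with Lie algebra $\mathfrak g^{\zeta\le0}$. Its Levi subgroup $L$ satisfies $L/S=L_1$. Define
$$\mathcal H_\sigma=\{gP_1\in G_1/P_1:g^{-1}x_0\in V^0\oplus V^+\},\qquad
\widetilde Z=N_1\backslash\{g\in G_1:gx_0\in V^0\oplus V^+\}.$$
The first is a Hessenberg variety in the sense of [GKM]. The second is an $L_1$-torsor over it, through $g\mapsto g^{-1}P_1$. Let $\rho:\widetilde Z\to V^0$ be the map $g\mapsto(gx_0)^0$. We denote a $P_1$-module and its associated bundle by the same letter, and we regard $V^-$ as the quotient $V_1/(V^0\oplus V^+)$.

**Proposition 4.3.1.**

1) *$\mathcal H_\sigma$ is the zero locus of a transversal section of $V^-$ on $G_1/P_1$.*

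2) *The map $(\rho,\chi):\widetilde Z\to V^0\times\mathbb C^*$ is smooth. Its relative tangent bundle descends to a vector bundle $\mathcal T$ on $\mathcal H_\sigma$, with class $V^+-\mathfrak n_1-1$. Its rank is $r=\dim V^+-\dim\mathfrak n_1-1$.*

3) *Let $E_\sigma^\circ$ be the part of $E_\sigma$ lying on no other component. Its normal bundle, with the zero section removed, is*
$$G\times_P\big(\widetilde Z\times_{V^0}V^{\zeta\le0}\big).$$
*A scalar $c$ acts on it through the action of $\sigma(c)$ on $\widetilde Z$. The leading term of $f\circ\pi$ at $[g,z,v]$ is $\chi(g)\chi(z)$.*

*Proof.* The map $g\mapsto gx_0$ from $G_1$ to $V_1$ is étale. This gives 1). It also shows that $\rho$ is smooth, with relative tangent bundle $V^+/\mathfrak n_1$. The group $\sigma(\mathbb C^*)$ preserves the fibres of $\rho$, and $\chi(\sigma)\neq0$. So the invariant form $d\log\chi$ maps this bundle onto the trivial line bundle, which gives 2).

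Consider the normal vector at $z_\sigma$ defined by the curve $\sigma(\tau)$. It is fixed by the unipotent group $N_1^-\times N_1$, and by the diagonal of $L_1$, which fixes the curve. It is multiplied by $c$ under $(\sigma(c),1)$. So the punctured normal bundle of the orbit of $z_\sigma$ is $G_1\times_{P_1^-}(N_1\backslash G_1)$. By transversality we may pull this bundle back to $\overline Y$. Now 3) follows from (4-2-1) and from $\chi(g\sigma(\tau)g')=\chi(gg')\tau^{\chi(\sigma)}$. ∎

## 5. The $b$-function

Choose coordinates on $V$ which are orthonormal for a Hermitian form invariant under a maximal compact subgroup. Let $f^*$ be obtained from $f$ by conjugating the coefficients. The $b$-function is defined by
$$f^*(\partial)f^{s+1}=b(s)f^s,\qquad b(s)=b_0\prod_{j=1}^{\deg f}(s+\beta_j);$$
see [Gy]. We shall compute
$$A_f(t)=\frac{1}{1-t}\sum_jt^{\beta_j}.$$

The $b$-function of $f^k$ is $\prod_{i=0}^{k-1}b(ks+i)$, so $A_{f^k}(t)=A_f(t^{1/k})$. In sections 5.1 and 5.2 we assume that $f$ is not a proper power. We write $\chi=\chi_0^m$ with $m\geq 1$ and $\chi_0$ indivisible. The group $G'=\ker\chi_0$ is connected, and $\mathbb C[U]^{G'}=\mathbb C[f^{\pm1}]$.

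### 5.1. Nearby cycles

Let $\mathcal D$ be the Weyl algebra of $V$; we refer to [HTT] for $\mathcal D$-modules. The Lie algebra $\mathfrak g$ acts on every $\mathcal D$-module through vector fields, with the sign for which it acts on $f$ by $-d\chi$. Let $M[a]$ be the generalized eigenspace of $M$ for the character $a\,d\chi$.

Call a holonomic module *admissible* if it is locally $\mathfrak g$-finite and all the $M[a]$ have finite dimension. For such a module put
$$\operatorname{ch}M=\sum_a\dim M[a]\;t^a .$$
Admissibility depends only on the composition factors, and $\operatorname{ch}$ is additive because $\mathfrak g$ is reductive. Hence $\operatorname{ch}$ may be applied to any identity between admissible modules in the Grothendieck group of holonomic modules. For complexes we take alternating sums.

Let $\psi_f$ be the exact functor of nearby cycles, taken over all eigenvalues of the monodromy [Ka]. Suppose that $f$ is invertible on $M$, and let $\mathbf t$ be the $\mathcal D$-linear automorphism $s\mapsto s+1$ of $M[s]f^s$. A *lattice* is a finitely generated $\mathcal D[s]$-submodule $\Lambda$ such that $\mathbf t\Lambda\subset\Lambda$ and $\bigcup_k\mathbf t^{-k}\Lambda=M[s]f^s$.

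One has $\psi_fM=\Lambda/\mathbf t\Lambda$ for a lattice taken from the Kashiwara–Malgrange filtration. The class of $\Lambda/\mathbf t\Lambda$ is the same for every lattice. Indeed any two lattices are commensurable, and $\Lambda/\Lambda'\simeq\mathbf t\Lambda/\mathbf t\Lambda'$ when $\Lambda'\subset\Lambda$.

For $\mathcal L=\mathcal O_U$ the next lemma is essentially contained in [LY, Theorem 1.1]. We give a direct proof.

**Lemma 5.1.1.** *Let $\mathcal L$ be a $G$-equivariant regular connection on $U$. Let $n(\mathcal L)$ be the sum of the multiplicities of $1,\chi_0,\dots,\chi_0^{m-1}$ in $\Gamma(U,\mathcal L)$. Then $\psi_f\Gamma(U,\mathcal L)$ is admissible, and*
$$\operatorname{ch}\psi_f\Gamma(U,\mathcal L)=n(\mathcal L)A_f(t).$$

*Proof.* Let $M$ be an equivariant holonomic module on which $f$ is invertible. On $\Lambda/\mathbf t\Lambda$ the operator $s$ has a minimal polynomial, so $\mathfrak g$ acts locally finitely. Moreover $\mathfrak g'$ acts semisimply on $M[s]f^s$. Hence $\operatorname{ch}\psi_fM=0$ if $M^{G'}=0$.

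We may assume that $\mathcal L$ is irreducible and has a nonzero section $u$ with character $\chi_0^k$. Then $f^{k/m}u$ is killed by $\mathfrak g$. It is therefore flat on the open orbit, and so on all of $U$. Thus $\mathcal L\simeq\mathcal O_Uf^{-k/m}$ and $n(\mathcal L)=1$. After a translation of $s$ we may take $\mathcal L=\mathcal O_U$. As $\mathbb C[U]/\mathbb C[V][f^{-1}]$ has no $G'$-invariants, we may then take $M=\mathbb C[V][f^{-1}]$ and $\Lambda=\mathcal D[s]f^s$.

We have $\Lambda^{G'}=\bigoplus_{k\in\mathbb Z}I_kf^{s+k}$, with ideals $I_k\subset\mathbb C[s]$. Clearly $I_k=(1)$ for $k\ge0$. We claim that
$$I_{-k}=\big(b(s-1)\cdots b(s-k)\big)\qquad(k>0).$$
The inclusion $\supset$ comes from the operator $f^*(\partial)^k$.

Conversely let $Df^s=p(s)f^{s-k}$ with $D\in\mathcal D[s]$. Using the Euler operator and reductivity, we may assume that $D$ lies in $\mathcal D$ and is semi-invariant. Give $\mathbb C[V]$ the scalar product for which $\partial_i$ is the adjoint of $x_i$. Then $\|f^{n+1}\|^2=b(n)\|f^n\|^2$. The adjoint of $D$ has the opposite character, so it sends $f^s$ to $p_1(s)f^{s+k}$ for a polynomial $p_1$. Computing $\langle Df^{n+k},f^n\rangle$ in two ways, we find
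$$p(n+k)=\overline{p_1(n)}\;b(n)\cdots b(n+k-1)\qquad(n\in\mathbb N).$$
This proves the claim.

It follows that $(\Lambda/\mathbf t\Lambda)^{G'}$ is a direct sum of copies of $\mathbb C[s]/(b)$, indexed by $k\ge0$. On the $k$-th copy $\mathfrak g$ acts by $(k-s)\,d\chi$, with eigenvalues $(k+\beta_j)\,d\chi$. ∎

For $\chi(\sigma)>0$, let $X_\sigma$ be the hypersurface $\chi_0(g)\chi_0(z)=1$ in the variety of Proposition 4.3.1, 3). It is a finite étale covering of $E^\circ_\sigma$. Let $\pi_\sigma:X_\sigma\to V$ and $\pi_Y:Y\to V$ be the maps induced by $\pi$.

**Proposition 5.1.2.**

1) $\operatorname{ch}\psi_f\pi_{Y+}\mathcal O_Y=(-1)^{\dim H/B}\,m\,|W_H|\,A_f(t)$.

2) *In the Grothendieck group,* $[\psi_f\pi_{Y+}\mathcal O_Y]=m\sum_{\chi(\sigma)>0}[\pi_{\sigma+}\mathcal O_{X_\sigma}]$.

*Proof.* 1) By Lemma 4.1.2, the $i$-th cohomology module of $\pi_{Y+}\mathcal O_Y$ is $\Gamma(U,\mathcal L^i)$, where $\mathcal L^i$ is a Gauss–Manin connection with fibre $H^{i+\dim H/B}(H/B)$ at $x_0$.

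Evaluation at $x_0$ identifies the sections of character $\chi_0^k$ with the vectors of character $\chi_0^k|_H$. It is surjective because $Gx_0$ is closed in the affine variety $U$. It is injective because such a section becomes flat after multiplication by $f^{k/m}$.

The $H$-module $H^*(H/B)$ is induced from the trivial $H^0$-module $H^*(H^0/B)$. So each $\chi_0^k$ occurs in it $|W_H|$ times, in even degrees. Now apply Lemma 5.1.1.

2) This is A'Campo's argument [AC], in relative form. We pass to constructible sheaves by the Riemann–Hilbert correspondence. Nearby cycles commute with the proper map $\pi$, so we may work on $\overline Y$.

For a local system with finite monodromy on the complement of a simple normal crossing divisor, $Rj_*$ and $j_!$ have the same class. Indeed, on a stratum of codimension $c>0$ one has $R^ij_*=R^0j_*\otimes\Lambda^i\mathbb C^c$, and the alternating sum vanishes. So we may start from the constant sheaf of $Y$, extended by zero.

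Restrict its nearby cycles to a stratum of the zero fibre which lies on exactly $c$ components. If $\chi(\sigma)=0$ for one of them, the restriction vanishes, because the cohomology of a disc relative to its centre is zero. Otherwise $R^i\psi=R^0\psi\otimes\Lambda^i\mathbb C^{c-1}$, so the class vanishes for $c>1$.

On $E_\sigma^\circ$ we get the direct image of the constant sheaf of the covering on which the leading term of $f\circ\pi$ equals $1$. This covering consists of $m$ copies of $X_\sigma$. By the remark above, extension by zero from $E_\sigma^\circ$ may be replaced by the direct image. ∎

### 5.2. The contribution of a divisor

Consider the following rational function on $T$:
$$\prod_{\alpha\in\Delta_0''}(1-z^{-\alpha})\Big/\prod_{w\in\Delta_1''}(1-z^{-w}).$$
Expand $(1-z^{-w})^{-1}$ as $\sum_{k\ge0}z^{-kw}$ if $w(\eta)<0$, and as $-\sum_{k\ge1}z^{kw}$ if $w(\eta)>0$. Only finitely many terms of the product are trivial on $S$.

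**Definition 5.2.1.** The sum of these terms, divided by $|W_H|$, is denoted by $\kappa(z)$. It is a Laurent polynomial on $T_1$, invariant under the Weyl group of $G_1$. If $H$ is finite, then $\kappa=1$.

For $\xi=\sigma/\chi(\sigma)$, put
$$\mathcal R_\xi(z)=\kappa(t^\xi z)\;\frac{\prod_{\alpha\in\Delta_0',\ \alpha(\xi)\ne0}\big(1-t^{-\alpha(\xi)}z^{-\alpha}\big)}{\prod_{w\in\Delta_1',\ w(\xi)\ne0}\big(1-t^{-w(\xi)}z^{-w}\big)}.$$
Here $\kappa(t^\xi z)$ is obtained by replacing each $z^\mu$ by $t^{\mu(\xi)}z^\mu$. We expand $\mathcal R_\xi$ in increasing powers of $t$. Its coefficients are then virtual characters of $L_1$ with rational coefficients, and they define classes in the rational $K$-theory of $G_1/P_1$. We write $\operatorname{eu}$ for the coherent Euler characteristic, and $\lambda_{-y}=\sum_i(-y)^i\Lambda^i$.

**Proposition 5.2.2.** *The cohomology modules of $\pi_{\sigma+}\mathcal O_{X_\sigma}$ are admissible, and*
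$$\operatorname{ch}\pi_{\sigma+}\mathcal O_{X_\sigma}=-(-1)^{\dim H/B}\,|W_H|\;\operatorname{eu}\big(\mathcal H_\sigma,\lambda_{-1}(\mathcal T^*)\otimes\mathcal R_\xi\big).$$
*This vanishes unless the weights of $V^0$ span the hyperplane $\sigma^\perp$ of $X^*(T_1)\otimes\mathbb Q$.*

*Proof.* The connected group $\widehat G=\{(g,c)\in G\times\mathbb C^*:\chi_0(g)c^{\chi_0(\sigma)}=1\}$ is a finite covering of $G$, and it acts on $X_\sigma$. Let $\widehat P$ and $\widehat L$ be the inverse images of $P$ and $L$. Put $Z=\{z\in\widetilde Z:\chi_0(z)=1\}$. Then $\pi_\sigma$ factors as
$$X_\sigma=\widehat G\times_{\widehat P}\big(Z\times_{V^0}V^{\zeta\le0}\big)\longrightarrow G\times_PV^{\zeta\le0}\hookrightarrow G/P\times V\longrightarrow V.$$
The direct image is $\widehat G$-equivariant, so $\mathfrak g$ acts on it by the differential of the group action. The characters of $\widehat G$ which are trivial on $G'$ are the $c^{-n}$, with differential $(n/\chi(\sigma))\,d\chi$. We must find their multiplicities.

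The first and third maps are smooth. Their direct images are computed by relative de Rham complexes, shifted by $r$ and by $\dim G/P$. The direct image under the closed embedding has its order filtration. The graded pieces are obtained by tensoring with the symmetric powers and the determinant of the normal bundle.

After pushing forward to $G/P$, all the sheaves involved are homogeneous. By Bott's formula [Bo], the alternating multiplicity of $c^{-n}$ in the cohomology of a homogeneous sheaf with fibre $F$ is $\dim\big(\lambda_{-1}(\mathfrak g^{\zeta>0})\otimes F\otimes c^n\big)^{\widehat L}$. Put
$$E=\lambda_{-1}(\mathfrak g^{\zeta\ne0})\otimes\operatorname{Sym}\big((V^{\zeta<0})^*\big)\otimes\operatorname{Sym}(V^{\zeta>0})\otimes\det V^{\zeta>0}.$$
The equivariant spectral sequences then show that the required alternating multiplicity is
$$(-1)^{r+\dim G/P}\sum_{i,j}(-1)^{i+j}\dim\big(H^j(Z,\Omega^i_{Z/V^0})\otimes E\otimes c^n\big)^{\widehat L},\tag{5-2-1}$$
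provided that all the spaces in this sum have finite dimension. Their finiteness also gives admissibility.

The element $(g,c)\in\widehat L$ acts on $Z$ through $g\sigma(c)\in L_1'$, where $L_1'=L_1\cap\ker\chi_0$. Taking invariants under the kernel of $\widehat L\to L_1'$ replaces $E$ by the part $E_n$ on which $S$ acts trivially and $\sigma$ has weight $n$. This part has finite dimension, since $\zeta$ has positive weights on the generators of both symmetric algebras.

Now $Z$ is an $L_1'$-torsor over the projective variety $\mathcal H_\sigma$. So the spaces in (5-2-1) are the finite dimensional spaces $H^j(\mathcal H_\sigma,\Lambda^i\mathcal T^*\otimes E_n)$.

By the definitions,
$$\sum_nE_n\,t^{n/\chi(\sigma)}=(-1)^{\dim V^{\zeta>0}}\,|W_H|\,\mathcal R_\xi .$$
By (C) we have $V^{\eta>0}\simeq(\mathfrak g/\mathfrak h)^{\eta>0}$. Hence $r+\dim G/P+\dim V^{\zeta>0}\equiv1+\dim H/B\pmod2$. This proves the formula.

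Suppose finally that the weights of $V^0$ do not span $\sigma^\perp$. Let $\mathfrak k$ be the kernel of the action of $\operatorname{Lie}L_1'$ on $V^0$. It meets $\operatorname{Lie}T_1$ nontrivially, so it has a zero weight and $\lambda_{-1}(\mathfrak k^*)=0$. It acts freely along the fibres of $Z\to V^0$, so it defines a subbundle of $\mathcal T$. Therefore $\lambda_{-1}(\mathcal T^*)=0$. ∎

### 5.3. The formula

Let $\Xi$ be the set of $\xi\in X_*(T_1)\otimes\mathbb Q$ such that $\chi(\xi)=1$ and the weights in $\Delta_1'$ which vanish at $\xi$ span $\xi^\perp$. These are the vertices of the arrangement of weights in the affine space $\chi=1$, so $\Xi$ is finite. For a root or weight $\mu$, put
$$\phi_{\mu,\xi}=\frac{1-y^{\epsilon}z^{-\mu}}{1-t^{-\mu(\xi)}z^{-\mu}},\qquad\epsilon=\begin{cases}1&\text{if }\mu(\xi)>0,\\0&\text{if }\mu(\xi)<0,\end{cases}$$
and $\phi_{\mu,\xi}=1$ if $\mu(\xi)=0$. Define
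$$\Phi(t,y,z)=\sum_{\xi\in\Xi}\kappa(t^\xi z)\;\frac{\prod_{w\in\Delta_1'}\phi_{w,\xi}}{\prod_{\alpha\in\Delta_0'}\phi_{\alpha,\xi}}.$$

**Theorem 5.3.1.** *Let $(G,V)$ satisfy (C); for instance, let it be regular or of parabolic type. Let $f$ be any relative invariant. Then $\Phi$ is regular at $z=1$, the function $\Phi(t,y,1)$ is a polynomial in $y$, and*
$$\sum_jt^{\beta_j}=(1-t)\,\frac{\partial}{\partial y}\Big|_{y=1}\Phi(t,y,1).$$

*Proof.* Replacing $f$ by $f^k$ replaces $t$ by $t^{1/k}$ in both $A_f$ and $\Phi$. So we may assume that $f$ is not a proper power. Every dominant element of $\Xi$ lies on a ray of $\Sigma$. Propositions 5.1.2 and 5.2.2 therefore give
$$A_f(t)=-\sum_{\xi\in\Xi\text{ dominant}}\operatorname{eu}\big(\mathcal H_\sigma,\lambda_{-1}(\mathcal T^*)\otimes\mathcal R_\xi\big).\tag{5-3-1}$$
By Proposition 4.3.1 and the Koszul resolution,
$$(1-y)\operatorname{eu}\big(\mathcal H_\sigma,\lambda_{-y}(\mathcal T^*)\,\mathcal R_\xi\big)=\operatorname{eu}\Big(G_1/P_1,\ \frac{\lambda_{-y}(V^{+*})\,\lambda_{-1}(V^{-*})}{\lambda_{-y}(\mathfrak n_1^*)}\,\mathcal R_\xi\Big),\tag{5-3-2}$$
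in $K$-theory with coefficients rational in $y$.

By the Weyl character formula, the right side is computed as follows. One divides the character of the argument by $\prod_{\alpha(\xi)<0}(1-z^{-\alpha})$ and sums over the Weyl orbit of $\xi$. The sum is regular at $z=1$, and one takes its value there. This also applies to a rational character which is regular at $z=1$, since both sides depend only on a finite jet at that point.

The sum so obtained is the part of $\Phi$ indexed by the orbit of $\xi$. Differentiate (5-3-2) at $y=1$ and compare with (5-3-1). ∎

### 5.4. Spaces of parabolic type

**Corollary 5.4.1.** *Suppose that $V$ is of parabolic type, or more generally that it satisfies (C) and has finitely many orbits. Then*
$$\sum_jt^{\beta_j}=(1-t)\sum_\xi n_\xi\;\kappa(t^\xi)\;t^{\nu(\xi)}\;\frac{\prod_{\alpha(\xi)>0}\big(1-t^{\alpha(\xi)}\big)^2}{\prod_{w(\xi)\neq0}\big(1-t^{|w(\xi)|}\big)}.$$
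*Here $\alpha\in\Delta_0'$ and $w\in\Delta_1'$, the sum runs over the dominant $\xi\in\Xi$ with $\dim V^0=\dim L_1-1$, and*
$$\nu(\xi)=\sum_{w(\xi)>0}w(\xi)-\sum_{\alpha(\xi)>0}\alpha(\xi),\qquad n_\xi=(-1)^r\int_{G_1/P_1}c_r(V^+-\mathfrak n_1)\,c_{\rm top}(V^-).$$

*Proof.* For $v\in V^0$ we have $\mathfrak gv\cap V^0=\mathfrak lv$. So $L_1$ has finitely many orbits in $V^0$. As $\sigma$ acts trivially on $V^0$, this gives $\dim V^0\le\dim L_1-1$. Since $\dim G_1=\dim V_1$, for nonempty $\mathcal H_\sigma$ we get
$$\dim\mathcal H_\sigma-r=\dim V^0-\dim L_1+1\le0 .$$
The Chern character of $\lambda_{-1}(\mathcal T^*)$ begins with $c_r(\mathcal T)$. By the Riemann–Roch theorem, the term of (5-3-1) therefore vanishes if the inequality is strict. Otherwise it equals $-\mathcal R_\xi(1)\int_{\mathcal H_\sigma}c_r(\mathcal T)$, which gives the stated expression. ∎

**Example 5.4.2.** Let $f$ be the determinant of $n\times n$ matrices, under left and right multiplication. Then $V_1$ consists of the diagonal matrices and $G_1$ is a torus. There are $n$ vertices. Each has $n_\xi=1$, $\nu(\xi)=1$ and $\kappa(t^\xi)=(1+t+\dots+t^{n-1})/n$. We find $\sum t^{\beta_j}=t+\dots+t^n$, which is Cayley's identity.

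**Example 5.4.3.** Let $V=\mathbb C^2\otimes\operatorname{Sym}^2\mathbb C^3$, which is of parabolic type in $F_4$. Here $H$ is finite. The weights are $a_i+x_j+x_k$, and $\chi$ is their sum. Three vertices contribute.

| $\xi=(a_1,a_2;x_1,x_2,x_3)$ | $\mathcal H_\sigma$ | $n_\xi$ | term multiplying $n_\xi$ |
|---|---|---|---|
| $\frac12(0,-1;1,0,0)$ | six points | $6$ | $t$ |
| $\frac16(-1,-2;2,1,0)$ | four rational curves | $4$ | $t^{5/6}-t+t^{7/6}$ |
| $\frac1{12}(0,-2;2,1,0)$ | a surface | $2$ | $t^{3/4}-t^{5/6}+t-t^{7/6}+t^{5/4}$ |

The total is $2t^{3/4}+2t^{5/6}+4t+2t^{7/6}+2t^{5/4}$. This agrees with the result obtained by microlocal calculus in [Ki].
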